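\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{Lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{hyp}[theo]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathcal W}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Ls}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\Sa}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\Rs}{\mathcal R}
\newcommand{\EE}{\mathsf E}
\newcommand{\skp}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\sl Step #1:}}
\renewcommand{\hat}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
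\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\diag}{diag}

\title[Tunneling and the divergence of WKB expansions]{Tunneling and the divergence of WKB expansions for Schr\"odinger and difference operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show how tunneling is encoded in the formal WKB series of the lowest eigenvalue at a single potential well. We treat Schr\"odinger operators with analytic potential in any dimension, and difference operators on $(\ep\Z)^d$ with harmonic confinement. Let $S$ be the Agmon distance to the nearest wells. Assume that these are resonant, that the minimal geodesics are unique and non-degenerate, and that there is no short geodesic loop. Then the Borel transform of the series continues analytically along $[0,2S)$ and blows up like $-C(2S-s)^{-2}$, where $C$ is an explicit sum of squares of tunneling amplitudes. This is the relation predicted by Br\'ezin, Parisi, Bogomolny and Zinn-Justin. No symmetry or separation of variables is required.
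\end{abstract}

\maketitle

\section{Introduction}

This paper studies the information on tunneling which is contained in the formal WKB expansion at one potential well. We consider Schr\"odinger operators
\begin{equation}\label{P}
P_\ep=-\ep^2\Delta+V+\ep V_1\quad\text{on } L^2(M),
\end{equation}
where $M$ is $\R^d$ or a flat torus, and difference operators
\begin{equation}\label{H}
(H_\ep u)(x)=\sum_{n\in\Z^d}a_n\,u(x+\ep n)+\skp{x}{Qx}\,u(x)\quad\text{on } \ell^2\big((\ep\Z)^d\big).
\end{equation}

Formal series for the low lying eigenvalues of \eqref{P} were constructed by Simon \cite{Si}, Helffer-Sj\"ostrand \cite{HS1} and Klein-Schwarz \cite{KS}. For difference operators this was done by Klein-Rosenberger \cite{KR1}, whose paper is our starting point. The series are computed from Taylor coefficients at one well and give the eigenvalue up to $O(\ep^\infty)$. The tunneling amplitude, of size $e^{-S/\ep}$, is invisible at this accuracy. It is obtained by a separate analysis along minimal geodesics (see \cite{HS1}, \cite{KR2}).

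Path integral computations of Br\'ezin-Parisi-Zinn-Justin \cite{BPZ}, Bogomolny \cite{Bo} and Zinn-Justin \cite{ZJ} predict that the two objects are nevertheless linked. The Borel transform of the series should be singular at $2S$, with a strength given by the square of the tunneling amplitude. The proofs known to us concern problems which reduce to ordinary differential equations: the quartic double well (Buslaev-Grecchi \cite{BG}, together with the method of Harrell-Simon \cite{HaS}) and the ion $H_2^+$ (Graffi-Grecchi-Harrell-Silverstone \cite{GGHS}). The exact WKB method (Voros \cite{Vo}, Delabaere-Dillinger-Pham \cite{DDP}, and recently \cite{Ni}, \cite{DS}) is one-dimensional as well. For heat kernels in higher dimension, convergence of the Borel transform near the origin is shown in \cite{LLT}. We prove the predicted relation in every dimension.

We assume

\begin{hyp}\label{hyp1}
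\begin{enumerate}
\item $V\geq0$ and $V_1$ are real valued and real analytic on $M$. If $M=\R^d$, then $\liminf_{|x|\to\infty}V>0$ and $|V_1|\leq C(1+V)$.
\item The set $\W$ of zeros of $V$, called wells, is finite and non-empty. In suitable orthonormal coordinates centered at $w\in\W$,
\[V(x)=\sum_j\omega_j(w)^2x_j^2+O(|x|^3),\qquad 0<\omega_1(w)\leq\dots\leq\omega_d(w).\]
\end{enumerate}
\end{hyp}

We set $e_w=\sum_j\omega_j(w)+V_1(w)$, $e_0=\min_w e_w$ and $\W_0=\{w\,|\,e_w=e_0\}$. Let $d_V$ be the distance for the Agmon metric $V\,dx^2$, and let $\varphi_w=d_V(\cdot,w)$. By \cite{HS1}, $\varphi_w$ is analytic near $w$, with Hessian $\diag(\omega_j(w))$ at $w$, and there is a formal solution of
\begin{equation}\label{WKB}
\Big(P_\ep-\ep\sum_{k\geq0}E_{w,k}\,\ep^k\Big)\Big(e^{-\varphi_w/\ep}\sum_{k\geq0}\ep^ku_{w,k}\Big)=0
\end{equation}
with $E_{w,0}=e_w$ and $u_{w,0}(w)=\prod_j(\omega_j(w)/\pi)^{1/4}$. The numbers $E_{w,k}$ are unique. The Borel transform of the eigenvalue series is
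\[B_w(s)=\sum_{k\geq0}E_{w,k+1}\frac{s^k}{k!}\,.\]

A \emph{ray} is a non-constant solution of
\begin{equation}\label{ham}
\dot x=2\xi,\qquad\dot\xi=\nabla V(x)
\end{equation}
with $|\xi|^2=V(x)$. It is an Agmon geodesic, of length $\int2V\,dt$. An \emph{instanton} from $w$ to $w'$ is a ray which tends to $w$ as $t\to-\infty$ and to $w'$ as $t\to+\infty$.

\begin{hyp}\label{hyp2}
The well $o\in\W_0$ is not the only well. With $S=\min_{w\neq o}d_V(o,w)$ and $\Nb=\{w\in\W\,|\,d_V(o,w)=S\}$ we assume:
\begin{enumerate}
\item $\Nb\subset\W_0$, and for each $w\in\Nb$ there is exactly one instanton $\gamma_w$ of length $S$ from $o$ to $w$.
\item The Hessian $D_\perp^2(\varphi_o+\varphi_w)$ normal to $\gamma_w$ is positive definite.
\item There is no instanton from $o$ to $o$ of length $\leq2S$.
\end{enumerate}
\end{hyp}

Conditions (a) and (b) are the usual ones in the theory of tunneling, from which we recall the following (see \cite{HS1}, \cite{He}). There is an open set $\Omega$, containing $o$ and the curves $\gamma_w$ without their endpoints $w$, on which $\varphi_o$ is smooth, such that the backward flow lines of $\nabla\varphi_o$ stay in $\Omega$ and tend to $o$. The amplitudes $u_{o,k}$ extend to $\Omega$ by the transport equations. The same holds for $\varphi_w$ and $u_{w,k}$ along $\gamma_w$. The positive number
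\begin{equation}\label{kappa}
\kappa_w=2\,(2\pi)^{\frac{d-1}2}\,\frac{\sqrt V\,u_{o,0}\,u_{w,0}}{\sqrt{\det D_\perp^2(\varphi_o+\varphi_w)}}\,(x),\qquad x\in\gamma_w,
\end{equation}
does not depend on $x$. It is the tunneling amplitude: for a symmetric double well the eigenvalue splitting is $2\kappa_w\ep^{1/2}e^{-S/\ep}(1+o(1))$. Finally, by asymptotic integration (\cite{Ha}, Chapter X),
\begin{equation}\label{rate}
\gamma_w(t)-w=e^{-2\omega_wt}\big(\nu_w+O(e^{-\delta t})\big),\qquad t\to+\infty,
\end{equation}
where $\delta>0$, $\omega_w$ is one of the $\omega_j(w)$, and $\nu_w\neq0$ is a corresponding eigenvector of $\varphi_w''(w)$.

Our main result is

\begin{theo}\label{main}
Assume Hypotheses \ref{hyp1} and \ref{hyp2}. Write $E_k=E_{o,k}$ and
\[C_o=\sum_{w\in\Nb}\frac{\kappa_w^2}{2\omega_w}\,.\]
\begin{enumerate}
\item $B_o$ converges near $0$ and continues analytically along $[0,2S)$. For some $\delta>0$,
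\begin{equation}\label{sing}
B_o(s)=-\frac{C_o}{(2S-s)^2}\Big(1+O\big((2S-s)^\delta\big)\Big),\qquad s\uparrow2S.
\end{equation}
\item The series $\sum E_k\ep^k$ diverges and is not Borel summable. Moreover
\[\limsup_{k\to\infty}\frac{(2S)^{k+1}}{k!}|E_k|\geq C_o .\]
\item Suppose that, in the coordinates of Hypothesis \ref{hyp1} at $o$, the Taylor coefficients of $\varphi_o$ of degree $\geq3$ and those of $\Delta\varphi_o+V_1$ of degree $\geq1$ are $\leq0$. Then $E_k\leq0$ for $k\geq1$, the radius of convergence of $B_o$ is exactly $2S$, and
\[\lim_{n\to\infty}\frac1n\sum_{k=1}^n\frac{(2S)^{k+1}}{k!}E_k=-C_o .\]
\end{enumerate}
\end{theo}

Thus the formal series at one well determines the tunneling exponent and, for a double well with given $\omega_w$, the prefactor. For $d=1$, $V=x^2(1-x)^2$ and $V_1=0$ one has $S=\frac16$ and $C_o=\frac2\pi$, in agreement with the formula $E_k\sim-\frac2\pi3^{k+1}k!$ of \cite{BPZ}. A non-separable example satisfying (c) is given in Section \ref{sec7}.

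\begin{cor}\label{lattice}
In \eqref{H}, let $Q$ be positive definite. Let $t_0(\xi)=\sum_na_ne^{-in\cdot\xi}$ be real analytic and non-negative, and let it vanish exactly on $2\pi\Z^d$, with non-degenerate Hessian. Assume that the periodic potential $V(y)=t_0(Q^{1/2}y)$ on $\R^d$ satisfies Hypothesis \ref{hyp2} at $o=0$. Then Theorem \ref{main} holds for the asymptotic expansion $\ep\sum E_k\ep^k$ of the lowest eigenvalue of $H_\ep$.
\end{cor}

No sign condition on the $a_n$ is needed. For real $a_n$ as in \cite{KR1}, the expansion is the one constructed there. Although $H_\ep$ has only one well in $x$, its series diverges because of tunneling in momentum space. Shifting the lattice imposes Floquet conditions in $y$, so the $\kappa_w$ measure the dependence of the eigenvalue on the position of the lattice (cf.\ \cite{Ou}).

The continuation in Theorem \ref{main} comes from a result which locates all real singularities. Let $\Ls(w,w')$ be the set of total lengths of finite chains of instantons leading from $w$ to $w'$. The empty chain is allowed if $w=w'$.

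\begin{theo}\label{poisson}
Assume Hypothesis \ref{hyp1}. There are a matrix $\EE(\lambda)$ and a matrix $\hat\EE$ of distributions on $\R$, both indexed by $\W_0$, with the following properties.
\begin{enumerate}
\item For small $\ep$, the $\#\W_0$ lowest eigenvalues of $P_\ep$ are those of $\ep\EE(1/\ep)$. If $T>0$ and $\chi\in C_0^\infty(\R)$ equals $1$ near $[0,T]$, then
\[\EE(1/\ep)=\skp{\hat\EE}{\chi e^{-s/\ep}}+O(e^{-T/\ep}).\]
\item $\hat\EE_{w'w}$ is supported in $[d_V(w,w'),\infty)$ and is analytic near every point outside $\Ls(w,w')$.
\item $B_w$ converges near $s=0$, and there $\hat\EE_{ww}=e_0\delta_0+\mathbf 1_{s>0}B_w$.
\end{enumerate}
\end{theo}

Under Hypothesis \ref{hyp2}, $\Ls(o,o)$ does not meet $(0,2S)$. So $\hat\EE_{oo}$ is the continuation of $B_o$ to this interval.

\begin{rem}
We do not study non-real singularities of $B_o$. For this reason the growth of $E_k$ is bounded only from below in (b), and is determined only in the mean in (c). Difference operators with $x$-dependent coefficients or non-quadratic potential, which are allowed in \cite{KR1}, are not covered.
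\end{rem}

Several ideas are taken from earlier work. That the Laplace transform in $1/\ep$ leads to a wave equation whose singularities follow classical paths goes back to Balian-Bloch \cite{BB} and Voros \cite{Vo}. Theorem \ref{poisson} is an analogue of the Poisson relation of \cite{Ch2}, \cite{DG}. The Sobolev estimate at a well is a simple case of the radial estimates in \cite{Va}. Proposition \ref{local} is related to the Fuchsian Cauchy problem of \cite{BaG} and to the regularity theorems in \cite{BFRZ}, \cite{GZ}. Long time WKB solutions at a hyperbolic fixed point are used in \cite{HS3}, \cite{BFRZ}. The final integration over the time spent at the second well is a rigorous form of the computation in \cite{Bo}, \cite{ZJ}.

The paper is organized as follows. Section \ref{sec2} contains the analysis at a well, and Section \ref{sec3} the resolvent estimate for complex $\ep$. Theorem \ref{poisson} is proved in Section \ref{sec4}. In Section \ref{sec5} we construct a parametrix for long times, which is used in Section \ref{sec6} to prove Theorem \ref{main}. Section \ref{sec7} treats difference operators and the example.

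\section{The transformed operator near a well}\label{sec2}

From now on $\lambda=1/\ep$ may be complex, $\sigma=\Re\lambda$, and
\[A=-\lambda^{-1}\Delta+\lambda V+V_1,\qquad\Box_z=-\Delta+V\partial_s^2+(V_1-z)\partial_s .\]
Thus $A=P_\ep/\ep$, and $\Box_z$ arises from $\lambda(A-z)$ by replacing $\lambda$ with $\partial_s$. We fix $r_0>0$ such that $4r_0\leq\omega_1(w)$ for all $w$, and such that $e_0$ is the only number of the form $e_w+2\sum\alpha_j\omega_j(w)$, $\alpha\in\N^d$, in the disc $|z-e_0|\leq3r_0$. We set
\[Z=\{r_0\leq|z-e_0|\leq3r_0\},\qquad\Gamma=\{|z-e_0|=2r_0\}.\]
Let $O_r=O_r(w)=\{\varphi_w<r\}$. We fix $\rho>0$ such that the sets $\overline{O_{9\rho}(w)}$ are disjoint coordinate patches, near which $\varphi_w$ is analytic with $\varphi_w''\geq c_0>0$.

In this section $w=0$ is a fixed well and $\varphi=\varphi_w$. Since $|\nabla\varphi|^2=V$,
\begin{equation}\label{conj}
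e^{\lambda\varphi}Ae^{-\lambda\varphi}=D-\lambda^{-1}\Delta,\quad D=X+q,\quad X=2\nabla\varphi\cdot\nabla,\quad q=\Delta\varphi+V_1 .
\end{equation}
Accordingly, $\Box_z=\partial_t(D-z)-\Delta$ in the coordinates $(x,t)$, $t=s-\varphi(x)$.

\begin{Lem}\label{rays}
\begin{enumerate}
\item A ray which stays in $O_{9\rho}$ for all negative (positive) times satisfies $\xi=\nabla\varphi$ ($\xi=-\nabla\varphi$) there. Its length between $0$ and $x$ is $\varphi(x)$. In particular every instanton has length $\geq\rho$.
\item A segment of a ray in $O_{9\rho}$ with endpoints $x,y$ has length at most $C(V(x)+V(y))$.
\item A ray of finite backward (forward) length tends to a well in that direction.
\end{enumerate}
\end{Lem}

\begin{proof}
The vectors $\zeta_\pm=\xi\pm\nabla\varphi$ satisfy $\dot\zeta_\pm=\pm2\varphi''\zeta_\pm$ and $|\zeta_+|^2+|\zeta_-|^2=4V$. So $|\zeta_-|$ decays exponentially forward in time, and $|\zeta_+|$ backward. This gives (a) and (b). In (c) the ray is bounded, because $V\geq c>0$ away from the wells. Hence $V(x(t))$ is uniformly continuous and integrable, and tends to $0$.
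\end{proof}

For a power series $u=\sum u_\alpha x^\alpha$ let $\|u\|_r=\sum|u_\alpha|r^{|\alpha|}$.

\begin{Lem}\label{taylor}
For $z\in Z$, $D-z$ is bijective on germs of holomorphic functions at $0$. With $L_z=(D-z)^{-1}\Delta$ we have for small $r$, uniformly in $z$,
\[\|(D-z)^{-1}f\|_r\leq C\|f\|_r,\qquad\|L_z^nf\|_{r/2}\leq C_r^n\,n!\,\|f\|_r .\]
\end{Lem}

\begin{proof}
Write $D=D_0+D_1$ with $D_0=\sum2\omega_jx_j\partial_j+q(0)$, and let $\mathsf N=x\cdot\nabla$. The operator $D_0-z$ multiplies $x^\alpha$ by a number of modulus $\geq c(1+|\alpha|)$. The series $D_1x^\alpha$ contains only monomials of degree $>|\alpha|$, and $\|D_1x^\alpha\|_r\leq C(1+|\alpha|)r^{|\alpha|+1}$. Hence $D-z$ is injective, and $(D_0-z)^{-1}D_1$ has norm $O(r)$. The Neumann series gives $\|(D-z)^{-1}f\|_r\leq C\|(1+\mathsf N)^{-1}f\|_r$. For $r'<r$ it follows that
\[\|L_zf\|_{r'}\leq\frac{C}{r'^2}\|\mathsf Nf\|_{r'}\leq\frac{C}{r'^2\log(r/r')}\|f\|_r .\]
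We apply this $n$ times, with the radii $2^{-j/n}r$.
\end{proof}

The next proposition says that no singularity is created at a well. We use Zerner's theorem (\cite{Ho}, Theorem 9.4.7): a holomorphic solution of a linear differential equation continues across a non-characteristic point of a $C^1$ boundary, provided that the coefficients and the right hand side are holomorphic near this point. We write $\WF_a$ for the analytic wave front set, and $(\xi,\tau)$ for the variables dual to $(x,t)$.

\begin{prop}\label{local}
Let $z\in Z$. Let $U$ be a distribution near $(x,t)=(0,t_0)$ with $\Box_zU=0$ and $\WF_a(U)\subset\{\xi=0\}$. Then $U$ is analytic near $(0,t_0)$.
\end{prop}

\begin{proof}
\step1 We may take $t_0=0$. By \cite{Ho}, Corollary 8.4.13, we can write $U=U_++U_-$ with $\WF_a(U_\pm)\subset\{\xi=0,\pm\tau>0\}$ for $|x|,|t|<3r$, where $r$ is small. Then $\Box_zU_+=-\Box_zU_-$ is analytic. Write $x=a+ib$ and $t=c+iy$. By \cite{Ho}, Theorem 8.4.15, for every $\delta>0$ and all sufficiently small $h>0$, one of the $U_\pm$ is the boundary value of a function $u$ holomorphic in the convex set
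\[W=\{|a|<2r,\ |c|<2r,\ \delta|b|<y<2h\}.\]
The other one is a boundary value from the mirror image of $W$ and is treated in the same way. We have $\Box_zu=F$, with $F$ holomorphic near $\overline W$.

\step2 Let $\beta=h/\delta$ and, for $0<\kappa\leq h/2$,
\begin{gather*}
Y=\frac{|a|^2+c^2}{r^2}+\frac{|b|^2}{\beta^2},\qquad\psi=h(2Y-1)_+^2+\kappa(1+Y),\\
G_\kappa=\{\psi<y<h\}.
\end{gather*}
The sets $G_\kappa$ are convex and increase as $\kappa$ decreases. On $\overline{G_\kappa}$ we have $Y<1$ and $\delta|b|\leq h\sqrt Y$. Hence $G_{h/2}\subset W$, and all boundary points of $G_\kappa$ with $y=h$ or $b=0$ lie in $W$.

We claim that the other boundary points are non-characteristic, if $\delta\ll c_0r$ and $\beta\ll r$. Put $n=2\,d\psi/dY\in(0,10h]$ and $\Theta=|a|^2/r^2+|b|^2/\beta^2$, so that $0<\Theta<1$. The gradients of $\psi$ are $\psi_a=na/r^2$, $\psi_b=nb/\beta^2$ and $\psi_c=nc/r^2$. The complex normal to $\{y=\psi\}$ is proportional to $(\zeta,-\theta)$, with $\zeta=\psi_b+i\psi_a$ and $\theta=1-i\psi_c$. The principal symbol at this covector is $-\theta\,(2\nabla\varphi(x)\cdot\zeta+\zeta\cdot\zeta/\theta)$. Now
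\[\Im\nabla\varphi(x)=\varphi''(a)b+O(|b|^3),\qquad\Re\nabla\varphi(x)=\nabla\varphi(a)+O(|b|^2).\]
Therefore $\Im(2\nabla\varphi\cdot\zeta)\geq c_0n\Theta$. On the other hand, since $n/\beta\leq10\delta$,
\[|\Im(\zeta\cdot\zeta/\theta)|\leq2|\psi_a||\psi_b|+|\psi_c|\big(|\psi_a|^2+|\psi_b|^2\big)\leq\frac{10\delta+100\delta^2}{r}\,n\Theta .\]
This proves the claim.

Suppose that $u$ continues to $G_\kappa$. The continuation agrees with $u$ on the convex set $G_\kappa\cap W$. By Zerner's theorem it extends near every boundary point. By convexity it extends to a neighbourhood of $\overline{G_\kappa}$, and hence to some $G_{\kappa'}$ with $\kappa'<\kappa$. The set of admissible $\kappa$ is thus open, and it is clearly closed. So $u$ continues to $\bigcup_\kappa G_\kappa\supset\{Y<\frac12,\ 0<y<h\}$.

\step3 There is now $r_1>0$ such that, for all small $y>0$, the functions $u_n=\partial_t^nu(\cdot,iy)$ have finite norm $\|u_n\|_{r_1}$. The equation gives $u_{n+1}=L_zu_n+(D-z)^{-1}\partial_t^nF(\cdot,iy)$. By Lemma \ref{taylor} and the Cauchy estimates for $F$,
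\[\|u_n\|_{r_1/2}\leq C(y)\,C_1^n\,n!,\]
with $C_1$ independent of $y$. Choosing $y<1/C_1$, we see that $u$ continues to a neighbourhood of $(0,0)$.
\end{proof}

\section{Resolvent estimates for complex $\ep$}\label{sec3}

As in the theory of distribution semigroups \cite{Ch1}, we work in the regions
\[\Lambda_K=\{\lambda\,|\,\sigma>K\log(2+|\Im\lambda|)\}.\]
For given $N$ and $\delta>0$, the function $|\lambda|^Ne^{-\delta\sigma}$ is uniformly small on $\Lambda_K$ if $K$ is large. Let $\A$ be the algebra of functions which are holomorphic near some $\overline{\Lambda_K}$ and are $O(|\lambda|^Ne^{C\sigma})$ there, for some $N,C$. We use the same notation for vector valued functions. The \emph{transform} of $f\in\A$ is the distribution
\[\skp{\hat f}{\chi}=\frac1{2\pi i}\int_{\partial\Lambda_K}f(\lambda)\tilde\chi(\lambda)\,d\lambda,\qquad\tilde\chi(\lambda)=\int e^{\lambda s}\chi(s)\,ds .\]
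It does not depend on $K$, and it inverts the Laplace transform of compactly supported distributions. If $f=O(|\lambda|^{-n}e^{C\sigma})$, then $\hat f$ is of class $C^m$ on $(-\infty,T]$ as soon as $n$ is large in terms of $K,C,T,m$.

\begin{Lem}\label{laplace}
Let $f,g\in\A$.
\begin{enumerate}
\item If $f=O(|\lambda|^Ne^{-T\sigma})$, then $\supp\hat f\subset[T,\infty)$.
\item Let $T\geq0$, and let $\chi\in C^\infty(\R)$ be $1$ on $(-\infty,T]$ and $0$ for large $s$. Then $f(\lambda)=\skp{\hat f}{\chi e^{-\lambda s}}+O(|\lambda|^Ne^{-T\sigma})$ in some $\Lambda_K$, for some $N$.
\item $\hat{fg}=\hat f*\hat g$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a) we move the contour to the right. For (b) let $\theta=-\chi'$. Then $\skp{\hat f}{\chi e^{-\lambda s}}$ is the integral of $f(\lambda')\tilde\theta(\lambda'-\lambda)/(2\pi i(\lambda'-\lambda))$ over a contour to the right of $\lambda$. Moving it to $\partial\Lambda_K$ produces the residue $f(\lambda)$. On $\partial\Lambda_K$ we have, for all $n$,
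\[|\tilde\theta(\lambda'-\lambda)|\leq C_n(1+|\lambda'-\lambda|)^{-n}|\lambda'|^Ce^{-T\sigma}.\]
This bounds the remaining integral for $\lambda\in\Lambda_{K+1}$. Part (c) follows from (a) and (b).
\end{proof}

Let $\chi_w\in C_0^\infty(O_{5\rho}(w))$ be $1$ on $O_{4\rho}(w)$. Let $\X$ be the space of functions with $\|f\|_\X=\|f\|_{L^2}+\sum_w\|\chi_wf\|_{H^k}<\infty$.

\begin{prop}\label{res}
There are $k,K,N$ and operators $R=R(\lambda,z):\X\to L^2(M)$, holomorphic in $\lambda\in\Lambda_K$ and $z\in Z$, such that $(A-z)Rf=f$ and
\[\|Rf\|_{L^2}+\sum_w|(Rf)(w)|\leq C|\lambda|^Ne^{C\sigma}\|f\|_\X .\]
For real $\lambda$, $R$ is the resolvent of $A$.
\end{prop}

\begin{proof}
\step1 We embed $O_{9\rho}(w)$ in a flat torus and extend $X$ and $q$ smoothly to it. Let $W\geq0$ be smooth, zero on $O_{7\rho}$ and equal to a constant $W_0$ outside $O_{8\rho}$. Put $G=X+q+W-\lambda^{-1}\Delta$. We claim that, for suitable $k$ and $W_0$,
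\begin{equation}\label{model}
\|u\|_{H^k}\leq C\|(G-z)u\|_{H^k},\qquad\sigma\geq0,\ |\lambda|\text{ large},\ z\in Z .
\end{equation}
Let $m(x)$ be the least eigenvalue of the symmetric part of the Jacobian of $X$, so that $m\geq2c_0$ on $O_{9\rho}$. Let $C_0=\sup(|\operatorname{div}X|+|q|+|z|)$. The operator $-\lambda^{-1}\Delta$ is accretive and commutes with derivatives. Hence
\[\Re\big(\nabla^k(G-z)u,\nabla^ku\big)_{L^2}\geq\int(km+W-C_0)|\nabla^ku|^2-C_k\|u\|_{H^{k-1}}\|u\|_{H^k}.\]
We take $k$ large, and then $W_0\geq C_0+1+k\sup|m|$. This gives \eqref{model} with an additional term $C\|u\|_{L^2}$ on the right.

If \eqref{model} were false, compactness would give $z\in Z$ and $0\neq u\in H^k$ with $(X+q+W-z)u=0$. Here $u\in C^{j+1}$ with $j$ large. Since $z$ is not an eigenvalue of $D_0$, we have $u=O(|x|^j)$ at $0$. Integrating along the backward flow of $X$ gives $|u(x)|\leq Ce^{(C_0-2c_0j)t}$ near $0$, for all $t>0$. So $u$ vanishes near $0$, and then on $O_{9\rho}$. Consequently
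\[0=\Re\big((X+q+W-z)u,u\big)_{L^2}\geq(W_0-C_0)\|u\|^2,\]
a contradiction. As $G-z$ is elliptic of index zero, it is invertible.

\step2 Let $V_\infty\geq c>0$ be smooth and equal to $V$ outside the sets $O_\rho(w)$, and let $A_\infty$ be the corresponding operator. Let $\psi$ be smooth, equal to $\delta>0$ on each $O_{3\rho}(w)$ and zero outside the sets $O_{4\rho}(w)$, with $|\nabla\psi|^2\leq V_\infty/2$. Then
\[e^{\lambda\psi}A_\infty e^{-\lambda\psi}=-\lambda^{-1}\Delta+(2\nabla\psi\cdot\nabla+\Delta\psi)+\lambda(V_\infty-|\nabla\psi|^2)+V_1,\]
and the second term is antisymmetric. For large $\sigma$ the Lax-Milgram lemma gives
\begin{equation}\label{ext}
\|e^{\lambda\psi}(A_\infty-z)^{-1}e^{-\lambda\psi}\|_{L^2\to L^2}\leq1 .
\end{equation}

\step3 Let $\chi_w'\in C_0^\infty(O_{7\rho}(w))$ be $1$ on $O_{6\rho}(w)$. Let $\chi_\infty'$ be smooth, $0$ on the sets $O_\rho(w)$ and $1$ outside the sets $O_{2\rho}(w)$. Put
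\[R_0f=\sum_w\chi'_we^{-\lambda\varphi_w}(G_w-z)^{-1}e^{\lambda\varphi_w}\chi_wf+\chi_\infty'(A_\infty-z)^{-1}\Big(1-\sum_w\chi_w\Big)f .\]
Then $(A-z)R_0=1+\mathcal E$, where $\mathcal E$ consists of the commutators of $A$ with $\chi_w'$ and $\chi_\infty'$.

The terms with $\chi_w'$ are supported in $\{\varphi_w\geq6\rho\}$, where the norm of $\X$ is that of $L^2$. By \eqref{model} they are $O(|\lambda|^{k+1}e^{-\rho\sigma})\|f\|_\X$. The term with $\chi_\infty'$ is supported in the sets $\overline{O_{2\rho}(w)}$. On $O_{3\rho}(w)$ the function $(A_\infty-z)^{-1}(1-\sum\chi_w)f$ solves the homogeneous equation, and by \eqref{ext} it is $O(e^{-\delta\sigma})\|f\|$ in $L^2$. By interior elliptic estimates this term is $O(|\lambda|^Ne^{-\delta\sigma})\|f\|$ in $H^k$.

So $\|\mathcal E\|_{\X\to\X}\leq\frac12$ on $\Lambda_K$ for large $K$, and we set $R=R_0(1+\mathcal E)^{-1}$. For large real $\lambda$, the harmonic approximation \cite{Si}, \cite{HS1} shows that the spectrum of $A$ below $e_0+3r_0$ consists of $\#\W_0$ eigenvalues tending to $e_0$. Hence $R$ is then the resolvent.
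\end{proof}

\section{Proof of Theorem \ref{poisson}}\label{sec4}

For $w\in\W_0$ and $\eta\in(5\rho,6\rho)$ we set $f_w=\mathbf 1_{O_\eta(w)}e^{-\lambda\varphi_w}\in\X$. Its transform is $\mathbf 1_{O_\eta(w)}\delta(s-\varphi_w)$. A \emph{past set} is a set $\D=\{(x,s)\,|\,s<p(x)\}$ with $|p(x)-p(y)|\leq d_V(x,y)$, or the whole of $M\times\R$.

We use two standard facts on an equation $\Box_zU=F$ with analytic coefficients. The set $\WF_a(U)\setminus\WF_a(F)$ is characteristic (\cite{Ho}, Theorem 8.6.1). Where the operator is of real principal type, this set is invariant under the bicharacteristic flow (\cite{Ma}, Theorem 4.3.7). The characteristic covectors of $\Box_z$ are the multiples of $\xi\,dx-ds$ with $|\xi|^2=V(x)$. Away from the wells, $\Box_z$ is of real principal type, and its bicharacteristics are the rays, along which $s$ increases by the length.

\begin{prop}\label{prop}
Let $z\in Z$, and let $U$ be a distribution on a past set $\D$ which vanishes for $s<-C$.
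\begin{enumerate}
\item If $\Box_zU=0$, then $U=0$.
\item If $\D=M\times\R$ and $\Box_zU=\partial_s\hat f_w$, then $U$ is analytic near $(w',s)$ for every $w'\in\W$ and every $s\notin\Ls(w,w')+\{0,2\eta\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Rs$ be the set of $(x,\xi,s)$ with $|\xi|^2=V(x)$ such that one of the covectors $\pm(\xi\,dx-ds)$ at $(x,s)$ lies in $\WF_a(U)$. It is closed over $\D$, and $s\geq-C$ on it. In case (b), a characteristic point of $\WF_a(\hat f_w)$ satisfies either $\xi=\nabla\varphi_w$, $s=\varphi_w\leq\eta$, or $\xi=-\nabla\varphi_w$, $s=\varphi_w=\eta$.

\step1 We follow the ray through a point of $\Rs$ with $x\notin\W$ backward. It stays in $\D$. If it does not meet the wave front set of the source, it stays in $\Rs$ and has finite length. By Lemma \ref{rays} one of the following holds:
\begin{itemize}
\item[(i)] the ray starts from a well $w''$ at $s=s''$, and $(w'',0,s'')\in\Rs$;
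\item[(ii)] we are in case (b), and the ray starts from $w$ at $s=0$;
\item[(iii)] we are in case (b), and the ray ends in $w$ at $s=2\eta$.
\end{itemize}

\step2 Let $(w',0,s')\in\Rs$, with $(w',s')\neq(w,0)$ in case (b). We show that $\Rs$ contains a point of a ray which ends in $w'$ at $s=s'$.

The equation is homogeneous near $(w',s')$. By Proposition \ref{local} there are points $(x_n,\xi_n,s_n)\in\Rs$ tending to $(w',0,s')$ with $\xi_n\neq\nabla\varphi_{w'}(x_n)$. By Lemma \ref{rays}(a) their backward rays reach $\partial O_r(w')$. For small $r$, Lemma \ref{rays}(b) shows that until then they stay in the region where the equation is homogeneous. The exit points therefore lie in $\Rs$, and a subsequence of them converges to some $(y,\zeta,s^*)\in\Rs$. The travel times tend to infinity, so the forward ray through $(y,\zeta)$ stays in $\overline{O_r(w')}$ and ends in $w'$. By Lemma \ref{rays}(b), the length of the $n$-th segment after a large fixed time is small, uniformly for large $n$. So the lengths of the segments tend to $r$, and $s^*=s'-r$, as required.

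\step3 Let $(w',0,s')\in\Rs$. By Steps 1 and 2, either we are in case (b) and $(w',s')$ is $(w,0)$ or $(w,2\eta)$, or there is an instanton of length $L\geq\rho$ from a well $w''$ to $w'$ such that (i) or (ii) holds at $s'-L$. Since $s\geq-C$ on $\Rs$, this can be repeated only finitely often. This proves (b).

In case (a) the procedure cannot stop. So $\Rs$ has no points over the wells, and by Step 1 it is empty. Then $U$ is analytic on $\D$, and it vanishes by continuation in $s$.
\end{proof}

Part (a) expresses finite speed of propagation: if $\hat f$ vanishes on a past set, so does $\hat{Rf}$. Together with Proposition \ref{res} it gives

\begin{cor}\label{regular}
Let $U$ vanish for $s<-C$ and solve $\Box_zU=F$ on a past set $\D$, where $F\in C_0^n(M\times\R)$ is supported in $s\geq0$. Then $U=\hat u$ on $\D$, where $u=\lambda^{-1}R\int e^{-\lambda s}F\,ds$, and $\|u\|_{L^2}\leq C\|F\|_{C^n}|\lambda|^{N+k-n}e^{C\sigma}$.
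\end{cor}

To integrate over $z$ we need a lemma of Hartogs type.

\begin{Lem}\label{hartogs}
Let $z\mapsto h_z\in\mathscr D'(\R)$ be holomorphic near $\Gamma$, and let each $h_z$ be analytic near $s_0$. Then $\oint_\Gamma h_z\,dz$ is analytic near $s_0$.
\end{Lem}

\begin{proof}
Let $F(s,z)$, $\Im s\neq0$, be the Cauchy transform of $\chi h_z$, where $\chi\in C_0^\infty$ is $1$ near $s_0$. Analyticity of $h_z$ near $s_0$ means that $F(\cdot,z)$ continues across $s_0$ from both sides. Expand $F=\sum c_n(z)(s-s_0-i)^n$. The functions $v_n=n^{-1}\log|c_n|$ are subharmonic. They satisfy $\limsup v_n\leq0$ locally uniformly, and $\limsup v_n<0$ at every point. By the mean value inequality and Fatou's lemma, $\limsup_n\sup_\Gamma v_n<0$. So the continuation from above is uniform on $\Gamma$, and the same holds from below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
Let $\Pi=-\frac1{2\pi i}\oint_\Gamma R\,dz$, so that $A\Pi=-\frac1{2\pi i}\oint_\Gamma zR\,dz$. For $w,w'\in\W_0$ we define elements of $\A$ by
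\[\mathsf a_{w'w}=(\Pi f_w)(w'),\qquad\mathsf b_{w'w}=(A\Pi f_w)(w').\]

\step1 Let $u_0=(D-z)^{-1}1$ near $w$. By Lemma \ref{taylor},
\begin{equation}\label{U0}
U_0=u_0\,\delta(t)+\mathbf 1_{t>0}\sum_{n\geq0}L_z^{n+1}u_0\,\frac{t^n}{n!},\qquad t=s-\varphi_w(x),
\end{equation}
converges for $x$ near $w$ and small $t$, and solves $\Box_zU_0=\delta'(t)$. For a small $s_1\leq\rho$, independent of $\eta$, it extends by zero to a solution of $\Box_zU_0=\partial_s\hat f_w$ on $\{s<s_1\}$. By Proposition \ref{prop}(a), $\hat{Rf_w}=U_0$ there. Note that $u_0(w)=(e_0-z)^{-1}$. So on $s<s_1$ the matrices $\hat{\mathsf a}$ and $\hat{\mathsf b}$ are diagonal, and $\hat{\mathsf a}_{ww}=\delta_0+\mathbf 1_{s>0}\alpha_w$, with $\alpha_w$ holomorphic near $[0,s_1]$.

\step2 Let $\delta=2\eta/n_0<s_1$ with a fixed $n_0\in\N$. Let $\mathcal C$ be the set of matrices $\mathsf c$ over $\A$ such that $\hat{\mathsf c}_{w'w}$ is supported in $[d_V(w,w'),\infty)$ and has analytic singular support in $\Ls(w,w')+\delta\N$. Supports and analytic singular supports add under convolution (\cite{Ho}, Section 8.5), so $\mathcal C$ is an algebra. By Proposition \ref{prop} and Lemma \ref{hartogs}, $\mathsf a,\mathsf b\in\mathcal C$.

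Let $\mathsf a_\delta=\diag\big(1+\int_0^\delta e^{-\lambda s}\alpha_w\,ds\big)$. We claim that $\mathsf a_\delta^{-1}\in\mathcal C$. A diagonal entry of its transform is $\delta_0+y$, where $y$ solves a Volterra equation. On $(0,\delta)$ this is $y+\alpha_w*y=-\alpha_w$. On $(j\delta,(j+1)\delta)$, $j\geq1$, it is
\[y(s)+\int_{j\delta}^s\alpha_w(s-s')y(s')\,ds'=-\int_{s-\delta}^{j\delta}\alpha_w(s-s')y(s')\,ds' .\]
By induction, $y$ extends from each of these intervals holomorphically to a neighbourhood of its closure. This proves the claim.

The transform of $\mathsf r=\mathsf a-\mathsf a_\delta\in\mathcal C$ vanishes for $s<\delta$. So $\mathsf r=O(|\lambda|^Ne^{-\delta\sigma/2})$ by Lemma \ref{laplace}(b). Hence $\mathsf a$ is invertible on some $\Lambda_K$, with $\mathsf a^{-1}=\sum_n(-\mathsf a_\delta^{-1}\mathsf r)^n\mathsf a_\delta^{-1}$. By Lemma \ref{laplace}(a), only finitely many terms contribute to the transform on a bounded interval. Therefore $\mathsf a^{-1}$ and $\EE:=\mathsf b\mathsf a^{-1}$ belong to $\mathcal C$.

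\step3 Put $\psi_w=\sum_{w'}(\Pi f_{w'})(\mathsf a^{-1})_{w'w}$. For large real $\lambda$, $\Pi$ is the spectral projection of rank $\#\W_0$. Thus the $\psi_w$ form the basis of its range with $\psi_w(w')=\delta_{ww'}$, and
\begin{equation}\label{basis}
A\psi_w=\sum_{w'}\psi_{w'}\EE_{w'w},\qquad\Pi f=\sum_w(\Pi f)(w)\,\psi_w .
\end{equation}
These identities persist for complex $\lambda$. They show that $\EE$ does not depend on $\eta$ and, with Lemma \ref{laplace}(b), they give (a). For later use we note that $\hat\psi_w$ is supported in $\{s\geq\varphi_w(x)\}$.

For $s<\delta$, Step 1 shows that $\hat\psi_w$ and $\hat\EE_{ww}$ are the convergent Borel transforms of formal series. By \eqref{basis} these series solve \eqref{WKB}, up to normalization. This gives (c).

\step4 The sets $\Ls(w,w')$ are countable. To see this, parametrize the rays starting from $w$ by $(y,t)\in\partial O_\rho(w)\times\R$, and let $\ell(y,t)$ be the length from $w$. Then $d\ell=\xi\cdot dx$. So the length of an instanton ending in $w'$ is a critical value of the analytic function $\ell+\varphi_{w'}(x(y,t))$, defined where $x(y,t)\in O_\rho(w')$. An analytic function has only countably many critical values \cite{SS}.

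Given $s\notin\Ls(w,w')$, we can therefore choose $\eta$ such that $s\notin\Ls(w,w')+\delta\N$. This proves (b).
\end{proof}

\section{Construction of a parametrix for long times}\label{sec5}

In this section $w=0$ belongs to $\Nb$. We write $\varphi=\varphi_w$ and $\omega=\omega_1(w)$.

\begin{prop}\label{heat}
There are a ball $\mathcal B$ around $0$ and analytic functions $\Sa_\tau(x,y)$ and $a_j(\tau,x,y)$ on $(0,\infty)\times\mathcal B\times\mathcal B$ such that, for every $N$,
\begin{gather*}
\K_\tau(x,y)=\lambda^{d/2}e^{-\lambda\Sa_\tau}\sum_{j=0}^N\lambda^{-j}a_j\\
\text{satisfies}\qquad(\partial_\tau+A)\K_\tau=-\lambda^{d/2-N-1}e^{-\lambda\Sa_\tau}\Delta_xa_N .
\end{gather*}
With $J_\tau(x,y)=\varphi(x)+\varphi(y)-\Sa_\tau(x,y)$, the following holds.
\begin{enumerate}
\item $\Sa_\tau$ is the action $\int(|\xi|^2+V)\,dt$ of a solution of \eqref{ham} going from $y$ to $x$ in time $\tau$. It is symmetric, $\Sa_\tau\geq d_V$, $\nabla_x\Sa_\tau=\xi(\tau)$ and $\nabla_y\Sa_\tau=-\xi(0)$. The functions $\tau\Sa_\tau$ and $\tau^{d/2-j}a_j$ are analytic up to $\tau=0$, and
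\[\tau\Sa_\tau=\tfrac14|x-y|^2+O(\tau^2),\qquad\tau^{d/2}a_0=(4\pi)^{-d/2}+O(\tau).\]
\item For $\tau\geq1$ we have $J_\tau=O(e^{-2\omega\tau})$ and $e^{e_0\tau}a_j=O(\tau^j)$, with all derivatives in $\tau,x,y$. For some $\delta>0$,
\[e^{e_0\tau}a_0=u_{w,0}(x)u_{w,0}(y)+O(e^{-\delta\tau}).\]
\item For $x,y$ in a compact segment of $\gamma_w\cap\mathcal B$ there is $m(x,y)\geq c>0$ with
\[J_\tau=m(x,y)e^{-2\omega_w\tau}\big(1+O(e^{-\delta\tau})\big),\qquad\nabla_{x,y}J_\tau=O(e^{-2\omega_w\tau}).\]
\end{enumerate}
\end{prop}

\begin{proof}
\step1 Let $x,y$ be complex, with $|x|,|y|\leq r$ and $r$ small. We write \eqref{ham} as
\[\ddot x=4\varphi''(0)^2x+n(x),\qquad n(x)=O(|x|^2).\]
The Dirichlet inverse of $-\partial_t^2+4\varphi''(0)^2$ on $[0,\tau]$ is bounded on $L^\infty$, uniformly in $\tau$. By contraction there is a unique small solution $x(t)$ with $x(0)=y$ and $x(\tau)=x$. It is holomorphic in $(x,y)$. Since $|x(t)|^2$ is convex in $t$, we have $|x(t)|\leq\max(|x|,|y|)$. So we may use Cauchy estimates on slightly smaller balls without leaving them along trajectories.

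The action solves $\partial_\tau\Sa+\nabla_x\Sa\cdot\nabla_x\Sa=V$. We solve the transport equations
\[(\partial_\tau+2\nabla_x\Sa\cdot\nabla_x+\Delta_x\Sa+V_1)a_j=\Delta_xa_{j-1},\qquad a_{-1}=0,\]
in the usual way, by
\begin{align}
a_0&=(2\pi)^{-d/2}\det(-\partial_x\partial_y\Sa_\tau)^{1/2}\exp\Big(-\int_0^\tau V_1(x(t))\,dt\Big),\label{vleck}\\
\frac{a_j}{a_0}(\tau,x,y)&=\int_0^\tau\frac{\Delta_xa_{j-1}}{a_0}(t,x(t),y)\,dt .\label{aj}
\end{align}
After rescaling time to $[0,1]$ the equation reads $\ddot x=2\tau^2\nabla V(x)$. This gives the behaviour at $\tau=0$, and (a) follows.

\step2 Let $\tau\geq1$, and let $\Psi_t$ be the flow of $X$. The curves $x^-(t)=\Psi_{-t}(y)$ and $x^+(t)=\Psi_{t-\tau}(x)$ solve the same equation as $x(t)$. Moreover $|\Psi_{-t}(y)|\leq Ce^{-2\omega t}$. Since $n(x^-+x^+)-n(x^-)-n(x^+)=O(|x^-||x^+|)$, the estimate for the Dirichlet problem gives
\begin{equation}\label{shadow}
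\|x(\cdot)-x^--x^+\|_{C^1([0,\tau])}\leq C\mu,\qquad\mu=\sup_t|x^-||x^+|+|x^-(\tau)|+|x^+(0)| .
\end{equation}
It follows that $\nabla_xJ_\tau=\nabla\varphi(x)-\xi(\tau)=O(\mu)$, and likewise $\nabla_yJ_\tau=O(\mu)$. In general $\mu=O(e^{-2\omega\tau})$, and $J_\tau(0,0)=0$. This gives the bound on $J_\tau$ in (b). Derivatives in $x,y$ are bounded by Cauchy estimates, and derivatives in $\tau$ by the equation $\partial_\tau J=-XJ+\nabla_xJ\cdot\nabla_xJ$.

For $x,y$ on $\gamma_w$ we have $\mu=O(e^{-2\omega_w\tau})$ by \eqref{rate}. Moreover $x^+(\tau/2)$ and $x^-(\tau/2)$ are $e^{-\omega_w\tau}(\nu+O(e^{-\delta\tau}))$ and $e^{-\omega_w\tau}(\nu'+O(e^{-\delta\tau}))$, where $\nu,\nu'$ are positive multiples of $\nu_w$. The derivative $\partial_\tau J_\tau$ is the conserved energy $|\xi|^2-V$. We evaluate it at $t=\tau/2$ by \eqref{shadow}:
\[\partial_\tau J_\tau=\omega_w^2e^{-2\omega_w\tau}\big(|\nu-\nu'|^2-|\nu+\nu'|^2+O(e^{-\delta\tau})\big).\]
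Integration from $\infty$ gives (c), with $m=2\omega_w\,\nu\cdot\nu'>0$.

\step3 By the transport equation,
\[\log\big(e^{e_0\tau}a_0(\tau,x,y)\big)=\log\big(e^{e_0}a_0(1,x(1),y)\big)-\int_1^\tau\big(q-e_0-\Delta_xJ_t(\cdot,y)\big)(x(t))\,dt .\]
Here $q(0)=e_0$. By \eqref{shadow} we may replace $x(t)$ with $x^-(t)$ for $t\leq\tau/2$ and with $x^+(t)$ for $t\geq\tau/2$, at the cost of an error $O(\tau e^{-\omega\tau})$. The first part converges exponentially to a function of $y$ alone. The second converges exponentially to
\[-\int_{-\infty}^0(q-e_0)(\Psi_tx)\,dt=\log\frac{u_{w,0}(x)}{u_{w,0}(0)}.\]
By \eqref{vleck}, $a_0$ is symmetric. So the limit of $e^{e_0\tau}a_0$ is a multiple of $u_{w,0}(x)u_{w,0}(y)$. The multiple is $1$, because
\[a_0(\tau,0,0)=e^{-V_1(0)\tau}\prod_j\Big(\frac{\omega_j}{2\pi\sinh2\omega_j\tau}\Big)^{1/2}.\]
In particular the $x$-derivatives of $\log a_0$ are bounded for all $\tau>0$. Now \eqref{aj} and Cauchy estimates give $a_j/a_0=O(\tau^j)$ by induction, on balls whose radii decrease to a positive limit. The $\tau$-derivatives are bounded by means of the transport equations.
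\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec6}

The continuation of $B_o$ to $[0,2S)$ is given by Theorem \ref{poisson}. We now prove \eqref{sing}. We write $\skp fg=\int fg\,dx$, without complex conjugation, and $\varrho=2S-s$. The identity $\skp{Rf}g=\skp f{Rg}$ holds for real $\lambda$, hence for all $\lambda$.

A function $f\in\A$, depending on $z\in\Gamma$, is called \emph{negligible} if $\hat f$ vanishes for $s<0$ and has $d+1$ bounded continuous derivatives on $(-\infty,2S)$, uniformly in $z$. The transform of $\lambda^{d/2}f$ is then bounded on $(-\infty,2S)$.

\step1 {\sl Reduction to a matrix element of the resolvent.}
Let $r>0$ be so small that $4r$ is less than the distance between any two wells, and that $\overline{O_{3r}(w)}$ lies in the ball of Proposition \ref{heat} for each $w\in\Nb$. Choose $\chi\in C_0^\infty(\Omega)$ equal to $1$ near $o$ and near each $\gamma_w\setminus O_r(w)$. For a large $N$ put
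\[v=\chi e^{-\lambda\varphi_o}\sum_{j=0}^N\lambda^{-j}u_{o,j},\qquad E^{(N)}=\sum_{j=0}^NE_j\lambda^{-j},\qquad g^\sharp=(A-E^{(N)})v .\]
Then $g^\sharp=g+O(|\lambda|^{k-N-1})$ in $\X$, where the commutator with $\chi$ gives
\[g=e^{-\lambda\varphi_o}\sum_{j=0}^{N+1}\lambda^{-j}b_j,\qquad\supp b_j\subset\supp\nabla\chi,\qquad b_0=2(\nabla\varphi_o\cdot\nabla\chi)\,u_{o,0}.\]
Let $c_0=\skp{\Pi v}v$ and $c_1=\skp{(A-E^{(N)})\Pi v}v$. Using $Rv=(E^{(N)}-z)^{-1}(v-Rg^\sharp)$ twice, we get
\begin{equation}\label{c01}
\begin{aligned}
c_0&=\skp vv-\frac1{2\pi i}\oint_\Gamma\frac{\skp{Rg^\sharp}{g^\sharp}}{(z-E^{(N)})^2}\,dz,\\
c_1&=\skp{g^\sharp}v-\frac1{2\pi i}\oint_\Gamma\frac{\skp{Rg^\sharp}{g^\sharp}}{z-E^{(N)}}\,dz .
\end{aligned}
\end{equation}
On the other hand, by \eqref{basis},
\[c_0=\sum_w\skp{\psi_w}v(\Pi v)(w),\qquad c_1+E^{(N)}c_0=\sum_{w,w'}\skp{\psi_{w'}}v\,\EE_{w'w}\,(\Pi v)(w).\]
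By finite speed of propagation, the transforms of $\skp{\psi_w}v$ and $(\Pi v)(w)$ are supported in $s\geq d_V(o,w)$. That of $\EE_{w'w}$ is supported in $s\geq d_V(w,w')$. So only the terms with $w=w'=o$ contribute for $s<2S$, and
\begin{equation}\label{volt}
\hat c_1=y*\hat c_0\quad\text{on }(-\infty,2S),\qquad y=\mathbf 1_{s>0}\Big(B_o(s)-\sum_{j<N}E_{j+1}\frac{s^j}{j!}\Big).
\end{equation}

\step2 {\sl Negligible terms.}
For large $N$, Proposition \ref{res} shows that replacing $g^\sharp$ by $g$ in $\skp{g^\sharp}v$ and $\skp{Rg^\sharp}{g^\sharp}$ produces negligible errors. The term $\skp gv$ is negligible, since $\nabla\varphi_o\neq0$ on $\supp\nabla\chi$.

By a partition of unity we write $g=g_\flat+\sum_{w\in\Nb}g_w$. Here $g_w$ is supported in a thin tube around a compact segment of $\gamma_w\cap O_r(w)$, and $\supp g_\flat$ meets none of the $\gamma_w$. Let
\[p_w(x)=\min_{y\in\supp g_w}\big(\varphi_o(y)+d_V(x,y)\big).\]
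Then $\hat{Rg_w}$ is supported in $\{s\geq p_w(x)\}$. For $w\neq w'$, the transform of $\skp{Rg_w}{g_{w'}}$ is therefore supported in $s\geq2S-4r+d_V(w,w')>2S$.

We claim that $\skp{Rg_\flat}{g}$ and $\skp{Rg_\flat}{g_w}$ are negligible. The wave front set of $\hat g_\flat$ lies on a compact family of rays which start from $o$ at $s=0$ and are different from the $\gamma_w$. Along a ray, $s+\varphi_o(x)$ is non-decreasing. If it stayed $\leq2S$, the ray would end in a well. It would then be an instanton from $o$ to $o$ of length $\leq2S$, or one of the $\gamma_w$, and both are excluded. By compactness there is $\delta>0$ such that all these rays leave the past set $\D_\delta=\{s+\varphi_o(x)<2S+\delta\}$ within a bounded time. Until then they avoid a neighbourhood of $\W$.

Let $\tilde V\geq V$ be smooth and positive, and equal to $V$ outside this neighbourhood. Let $U'$ be the forward solution of the strictly hyperbolic equation obtained from $\Box_zU'=\partial_s\hat g_\flat$ by replacing $V$ with $\tilde V$. By propagation of $C^\infty$ singularities (\cite{Ho}, Theorem 26.1.1), the wave front set of $U'$ in $\D_\delta$ lies on the above rays. Hence
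\[\Box_z(\hat{Rg_\flat}-U')=(\tilde V-V)\partial_s^2U'\]
is smooth in $\D_\delta$. We cut this function off outside $\D_{\delta/2}$ and apply Corollary \ref{regular}. This shows that $\hat{Rg_\flat}-U'$ makes a negligible contribution.

The contribution of $U'$ consists of integrals $\int U'(x,s-\varphi_o(x))\,b(x)\,dx$ with $b\in C_0^\infty(\Omega)$, and of their primitives. Such an integral is smooth for $s<2S+\delta$, unless one of the rays has $\xi=-\nabla\varphi_o(x)$ at a point of $\D_\delta$ with $x\in\Omega$. But that ray would return to $o$ without leaving $\D_\delta$. This proves the claim. All bounds are uniform in $z\in\Gamma$.

\step3 {\sl Insertion of the parametrix.}
It remains to study $\skp{Rg_w}{g_w}$. For $s<2S$ its transform involves $\hat{Rg_w}$ only on the past set $\D=\{s<2S-p_w(x)\}$. Since $p_w\geq\varphi_o\geq S-\varphi_w$, we have on $\D$
\[t:=s-S-\varphi_w(x)<0 .\]
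Let $\chi'$ be supported in the ball of Proposition \ref{heat} and equal to $1$ on $O_{3r}(w)$. Put $u=\chi'\int_0^{\tau_1}e^{z\tau}\K_\tau g_w\,d\tau$. By Proposition \ref{heat}(a), $\K_\tau g_w\to g_w$ as $\tau\to0$. Hence
\begin{multline}\label{param}
(A-z)u=g_w-\chi'e^{z\tau_1}\K_{\tau_1}g_w+[A,\chi']\int_0^{\tau_1}e^{z\tau}\K_\tau g_w\,d\tau\\
+\chi'\int_0^{\tau_1}e^{z\tau}(\partial_\tau+A)\K_\tau g_w\,d\tau .
\end{multline}
For $y\in\supp g_w$, Proposition \ref{heat} gives, with $\omega=\omega_1(w)$,
\begin{equation}\label{lower}
\varphi_o(y)+\Sa_\tau(x,y)\geq\max\big(p_w(x),\ S+\varphi_w(x)-Ce^{-2\omega\tau}\big).
\end{equation}
So on each compact subset of $\{t<0\}$, the transform $\hat u$ is independent of $\tau_1$ for large $\tau_1$, and the second term on the right of \eqref{param} does not contribute. We may thus let $\tau_1\to\infty$. The third term does not contribute on $\D$, since $p_w\geq S+r$ on $\supp\nabla\chi'$.

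After multiplication by $\lambda$, the transform of the last term is a finite sum of constant multiples of
\[\chi'(x)\int_0^\infty\!\!\int e^{z\tau}\big(s-\varphi_o(y)-\Sa_\tau(x,y)\big)_+^{N+j-1-d/2}\,\Delta_xa_N(\tau,x,y)\,b(y)\,dy\,d\tau,\]
with $j\geq0$ and $b$ smooth and supported in $\supp g_w$. For $t\leq0$ the bracket is at most $Ce^{-2\omega\tau}$, by \eqref{lower}. For small $\tau$ we have $a_N=O(\tau^{N-d/2})$, while each $x$-derivative costs at most $\tau^{-1}$. So, given $n$, these integrals are of class $C^n$ up to $t=0$ if $N$ is large. We extend them across $t=0$ to functions in $C_0^n$ and apply Corollary \ref{regular}.

It follows that for $s<2S$ the transform of $\lambda^{d/2}\skp{Rg_w}{g_w}$ is $\int_0^\infty e^{z\tau}k_\tau(s)\,d\tau+O(1)$, where $k_\tau$ is the transform of
\begin{equation}\label{Phi}
\begin{gathered}
\lambda^{d/2}\skp{\K_\tau g_w}{g_w}=\sum_j\lambda^{d-j}\iint e^{-\lambda\Phi_\tau}p_j(\tau,x,y)\,dx\,dy,\\
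\Phi_\tau(x,y)=\varphi_o(x)+\Sa_\tau(x,y)+\varphi_o(y).
\end{gathered}
\end{equation}
The sum is finite. Near $\gamma_w\times\gamma_w$ the leading amplitude is $p_0=b_0(x)\,a_0\,b_0(y)$.

\step4 {\sl Bounded times.}
At a critical point of $\Phi_\tau$ in $(x,y)$, the trajectory from $y$ to $x$ has $\xi(0)=\nabla\varphi_o(y)$ and $\xi(\tau)=-\nabla\varphi_o(x)$. It is then part of an instanton from $o$ to $o$ of length $\Phi_\tau$. By Hypothesis \ref{hyp2}(c) there is no such point with $\Phi_\tau\leq2S$. Hence $k_\tau$ is smooth near $(-\infty,2S]$, locally uniformly in $\tau>0$.

For small $\tau$ we substitute $y=x+\sqrt\tau\,y'$. On $\{\Phi_\tau\leq2S+1\}$ the variable $y'$ is bounded. By Proposition \ref{heat}(a), the phase and the amplitudes $\tau^{d/2}p_j$ are smooth in $(\sqrt\tau,x,y')$, and the $x$-gradient of the phase is $2\nabla\varphi_o+O(\sqrt\tau)\neq0$. So the uniformity persists as $\tau\to0$.

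Let $\vartheta(\tau)$ be smooth, $0$ for $\tau\leq\tau_0$ and $1$ for $\tau\geq\tau_0+1$, with $\tau_0$ large. Up to $O(1)$ we are left with
\[h_w(s,z)=\int\vartheta(\tau)e^{z\tau}k_\tau(s)\,d\tau .\]

\step5 {\sl Long times.}
In the tube we use coordinates $x=(\ell,x')$ and $y=(\ell',y')$, where $\ell,\ell'$ are arc length on $\gamma_w$ and $x',y'$ are normal coordinates. We have
\[\Phi_\tau=(\varphi_o+\varphi_w)(x)+(\varphi_o+\varphi_w)(y)-J_\tau(x,y).\]
By Hypothesis \ref{hyp2}(b) and Proposition \ref{heat}(b), for $\tau\geq\tau_0$ this is a uniformly convex function of $(x',y')$, with a non-degenerate minimum. By Proposition \ref{heat}(c) the minimal value is
\begin{equation}\label{Sigma}
\Sigma_\tau(\ell,\ell')=2S-m(\ell,\ell')e^{-2\omega_w\tau}\big(1+O(e^{-\delta\tau})\big).
\end{equation}
All $\tau$-derivatives of $\Sigma_\tau$ are bounded. The interpolation inequality $\|f^{(j)}\|\leq C\|f\|^{1-j/n}\|f\|_{C^n}^{j/n}$ on unit intervals, with $n$ large, shows that \eqref{Sigma} may be differentiated twice, with a smaller $\delta$.

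We apply the Morse lemma and the method of stationary phase in the $2d-2$ variables $(x',y')$. The expansion is uniform for $\sigma\geq1$, and \eqref{Phi} becomes
\[\iint e^{-\lambda\Sigma_\tau}\big(\lambda C_0+C_1+\lambda^{-1}C_2+O(|\lambda|^{-2}\tau^Ne^{-e_0\tau})\big)\,d\ell\,d\ell' .\]
The remainder is holomorphic in $\lambda$, and $C_j=O(\tau^Ne^{-e_0\tau})$. By Proposition \ref{heat}(b) and interpolation,
\[e^{e_0\tau}C_0=C_\infty(\ell,\ell')+O(e^{-\delta\tau}),\qquad\partial_\tau(e^{e_0\tau}C_0)=O(e^{-\delta\tau}).\]
Here $C_\infty$ is obtained by replacing $J_\tau$ with $0$ and $e^{e_0\tau}a_0$ with $u_{w,0}(x)u_{w,0}(y)$. On $\gamma_w$ we have $b_0=2\sqrt V\,u_{o,0}\,\partial_\ell\chi$. So \eqref{kappa} gives $C_\infty=\kappa_w^2\,\partial_\ell\chi\,\partial_{\ell'}\chi$, and
\begin{equation}\label{Cinf}
\iint C_\infty\,d\ell\,d\ell'=\kappa_w^2 .
\end{equation}
Thus $k_\tau$ is the integral over $(\ell,\ell')$ of
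\[C_0\,\delta'(s-\Sigma_\tau)+C_1\,\delta(s-\Sigma_\tau)+\mathbf 1_{s>\Sigma_\tau}\,O(\tau^Ne^{-e_0\tau}).\]
Let $\tau(s)$ be the solution of $\Sigma_\tau=s$, and let dots denote $\partial_\tau$. By \eqref{Sigma}, $\tau(s)=\frac1{2\omega_w}\log\frac1\varrho+O(1)$, and for some $\delta>0$ we have at $\tau=\tau(s)$
\[\dot\Sigma=2\omega_w\varrho\,(1+O(\varrho^\delta)),\qquad\ddot\Sigma=-4\omega_w^2\varrho\,(1+O(\varrho^\delta)).\]
Integration over $\tau$ shows that $h_w(s,z)$ is the integral over $(\ell,\ell')$ of
\[\Big[\frac1{\dot\Sigma}\,\partial_\tau\Big(\frac{\vartheta e^{z\tau}C_0}{\dot\Sigma}\Big)+\frac{\vartheta e^{z\tau}C_1}{\dot\Sigma}\Big]_{\tau=\tau(s)}+O\Big(\int_0^{\tau(s)}\tau^Ne^{|z-e_0|\tau}\,d\tau\Big).\]
For fixed $s<2S$ only bounded $\tau$ contribute to $h_w$, so it is an entire function of $z$. Since $2r_0\leq\omega_w/2$, we obtain with \eqref{Cinf}
\begin{equation}\label{hw}
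h_w(s,z)=O(\varrho^{-5/2})\quad(z\in\Gamma),\qquad h_w(s,e_0)=\frac{\kappa_w^2}{2\omega_w\varrho^2}\big(1+O(\varrho^\delta)\big).
\end{equation}

\step6 {\sl Proof of (a).}
By Steps 2 to 5, the transform of $\lambda^{d/2}\skp{Rg^\sharp}{g^\sharp}$ is $\sum_wh_w+O(1)$ on $(-\infty,2S)$. For $j=1,2$, the function $(z-E^{(N)})^{-j}-(z-e_0)^{-j}$ is holomorphic and zero at $\lambda=\infty$, so its transform is locally bounded. Convolution with it turns $O(\varrho^{-5/2})$ into $O(\varrho^{-3/2})$. By stationary phase, $\lambda^{d/2}\skp vv=1+\text{const}\cdot\lambda^{-1}+O(|\lambda|^{-2})$ for $\sigma\geq1$. Now \eqref{c01}, \eqref{hw} and Cauchy's formula show that on $(-\infty,2S)$ the transforms of $\lambda^{d/2}c_0$ and $\lambda^{d/2}c_1$ are $\delta_0+f_0$ and $f_1$, where $f_0,f_1$ are supported in $s\geq0$ and
\[f_0=O(\varrho^{-5/2}),\qquad f_1=-C_o\varrho^{-2}+O(\varrho^{-2+\delta}).\]
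By \eqref{volt}, $y+f_0*y=f_1$. We split the convolution at $s'=S$. Since $y(s')=O(s'^N)$ on $[0,S]$ and $f_0$ is bounded on $[0,S]$,
\[|f_0*y(s)|\leq C+C\int_S^s|y(s')|\,ds',\qquad S\leq s<2S .\]
Gronwall's lemma gives $y=O(\varrho^{-2})$, and hence $f_0*y=O(\varrho^{-1})$. This proves \eqref{sing}.

\step7 {\sl Proof of (b) and (c).}
By \eqref{sing}, $B_o$ is singular on the positive axis, so the series diverges and is not Borel summable. Put $\beta_k=(2S)^{k+1}E_k/k!$. Integrating \eqref{sing}, we see that the analytic continuation of $\sum_{k\geq1}\beta_kx^k$ along $[0,1)$ is asymptotic to $-C_o/(1-x)$ as $x\uparrow1$. This is impossible if $\limsup|\beta_k|<C_o$, which proves (b).

For (c), write the amplitude in \eqref{WKB} as a constant series times $\exp\sum\ep^kh_k$, with $h_k(o)=0$. By \eqref{conj},
\[Xh_0=e_0-q,\qquad Xh_k=E_k+m_k,\qquad m_k=\Delta h_{k-1}+\sum_{i+j=k-1}\nabla h_i\cdot\nabla h_j .\]
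By assumption $X=\sum2\omega_jx_j\partial_j-X_1$, where $X_1$ raises the degree and has non-negative Taylor coefficients. So the inverse of $X$ on series without constant term preserves non-negativity of the coefficients. By induction all $h_k$ and $m_k$ have non-negative coefficients, and $E_k=-m_k(o)\leq0$. By Pringsheim's theorem, the radius of convergence of $B_o$ is its first positive singular point, which is $2S$. The Tauberian theorem of Hardy and Littlewood (\cite{Har}, Theorem 96) then gives $n^{-1}\sum_{k\leq n}\beta_k\to-C_o$. \qed

\section{Proof of Corollary \ref{lattice} and examples}\label{sec7}

The map $u\mapsto\sum_xe^{ix\cdot\xi/\ep}u(x)$ transforms $H_\ep$ into $t_0(\xi)-\ep^2\skp{\partial_\xi}{Q\partial_\xi}$ on $\R^d/2\pi\Z^d$. With $\xi=Q^{1/2}y$, this is $P_\ep$ on a flat torus, with $V(y)=t_0(Q^{1/2}y)$ and $V_1=0$. There is one well, so the lowest eigenvalue has the expansion $\ep\sum E_{0,k}\ep^k$.

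The numbers $E_{0,k}$ depend only on the germ of $V$ at $0$. We may therefore pass to a finite covering torus, so large that the Agmon ball of radius $2S+1$ around $0$ in $\R^d$ embeds in it. All its wells are translates of $0$, and Hypotheses \ref{hyp1} and \ref{hyp2} hold on it, with the same $S$, $\kappa_w$ and $\omega_w$. Theorem \ref{main} now gives the corollary. \qed

\begin{rem}
The corollary applies to the discrete Laplacian, $t_0=2\sum(1-\cos\xi_j)$, whenever $Q$ is close to a fixed diagonal matrix. For diagonal $Q$ the variables separate. Each coordinate of a ray starting from $0$ is monotone, and the minimal instantons run along the axes and are non-degenerate. Unique non-degenerate minimal geodesics persist under perturbation.

Suppose that Hypothesis \ref{hyp2}(c) failed along a sequence of perturbations. The loops would converge to some $\gamma_w$ followed by its reverse. They would cross a fixed hyperplane normal to $\gamma_w$ near $w$ at points $y$ and $x$, a long time $\tau$ apart. The pair $(x,y)$ is a critical point of the restriction of $\Phi_\tau$ from \eqref{Phi}. This restriction is symmetric and strictly convex, so $x=y$. The trajectory from $y$ to $x$ is then invariant under time reversal and has $\xi=0$ at its midpoint. This is impossible on a ray.
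\end{rem}

We close with a non-separable double well for which Theorem \ref{main}(c) applies. On $\R^2$ let $\omega>c>0$ and
\[f=\frac{x^2}2-\frac{x^3}3+(\omega-cx)\frac{y^2}2,\qquad V=|\nabla f|^2,\qquad V_1=cx .\]
The wells are $o=(0,0)$ and $w=(1,0)$, with frequencies $1,\omega$ and $1,\omega-c$. Thus $e_o=e_w=1+\omega$. The rays starting from $o$ are gradient lines of $f$. Hence none of them returns to $o$, and $\varphi_o=f$ on their union. The only one which reaches $w$ is the segment $y=0$, $0<x<1$. So $S=\frac16$ and $\omega_w=1$.

The normal Hessian of $\varphi_o+\varphi_w$ tends to $2(\omega-c)>0$ at $w$. Since the two graphs $\xi=\nabla\varphi_o$ and $\xi=-\nabla\varphi_w$ are invariant under \eqref{ham}, its rank is constant along the segment. So Hypothesis \ref{hyp2} holds. We have $\Delta\varphi_o+V_1=1+\omega-2x$, so the sign conditions hold too. On the segment, $u_{o,0}=(\omega/\pi^2)^{1/4}(1-x)^{-1}$. Letting $x\to1$ in \eqref{kappa} gives $\kappa_w^2=\frac4\pi\sqrt{\omega/(\omega-c)}$. Therefore $B_o$ has radius of convergence $\frac13$, and
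\[\lim_{n\to\infty}\frac1n\sum_{k=1}^n\frac{E_k}{3^{k+1}k!}=-\frac2\pi\sqrt{\frac\omega{\omega-c}}\,.\]

\end{document}
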